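\documentclass[11pt, a4paper]{article}
\usepackage{times}
\usepackage{a4wide}
\usepackage[british]{babel}
\usepackage{enumerate}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{setup}[thm]{Set-up}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\ES}{\mathrm{ES}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}

\newcommand{\calA}{\mathcal{A}}
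\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Ohat}{\widehat{\calO}}
\newcommand{\Lhat}{\widehat{\calL}}
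\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Local Indecomposability of Hida Families in Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Greenberg and Coleman asked whether the Galois representation of an ordinary newform without complex multiplication can split at~$p$.
Ghate and Vatsal answered this for Hida families on $\GL_2$. We treat families on $\GL_n$ for every~$n$.
The results belong to three areas: (1) number theory, (2) modularity, (3) $p$-adic geometry.
For (1), we show that in a conjugate self-dual Hida family over a CM field which is Steinberg at one place,
each decomposition group above~$p$ is Zariski dense in a Borel subgroup. Nothing is assumed about the residual representation.
It follows that the members of the family are locally indecomposable in a set of weights of density one.
For (2), we show that if one step of the ordinary filtration splits in a family with Zariski dense image,
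then the family contains a dense set of classical holomorphic forms of irregular weight.
For (3), we prove a classicality theorem and a vanishing theorem for forms of weight $n-1$ on $\mathrm{U}(a,n-a)$.

MS Classification: 11F80 (primary), 11F33, 11G18, 14G22
\end{abstract}

\section{Introduction}

The Galois representation attached to a $p$-ordinary automorphic form on $\GL_n$ is upper triangular on a decomposition group above~$p$:
$$ \rho|_{G_{F_v}} \simeq \begin{pmatrix} \chi_1 & c_1 & & * \\ & \chi_2 & \ddots & \\ & & \ddots & c_{n-1} \\ 0 & & & \chi_n \end{pmatrix}.$$
The characters $\chi_j$ can be read off from the weight and the Hecke eigenvalues at~$p$. The extension classes $c_a$ cannot, and our subject is their non-vanishing.
For $n=2$, this is the question of Greenberg and Coleman that Deo and Wiese \cite{DW} study by means of dihedral deformations.
We work in any rank and obtain results of three kinds.

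\begin{enumerate}[(1)]
\item \underline{Number theory results:}

In a Hida family that is Steinberg at some place, none of the classes $c_1,\dots,c_{n-1}$ vanishes.
This is the main theorem. It answers the higher rank form of the question of Greenberg and Coleman for almost all members of such a family.

\item \underline{Modularity results:}

If $c_a$ vanishes in a family with Zariski dense image, then a dense set of its specialisations of irregular weight is classical.

\item \underline{Geometric results:}

On unitary Shimura varieties of signature $(a,n-a)$, Hodge--Tate cohomology classes give rise to classical holomorphic forms of weight $n-1$.
On the other hand, no such form is Steinberg at a split place.
\end{enumerate}

Precise statements follow.

\subsection{Number theory results}\label{sec:intro-nt}

Let $n \geq 2$ and let $F$ be an imaginary CM field with maximal totally real subfield~$F^+$.
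We assume that the places of $F^+$ above~$p$ split in~$F$, and we let $\Sigma$ consist of one place of~$F$ above each of them. Put
$$ T_0 = \prod_{v \in \Sigma} (\calO_{F_v}^\times)^n, \qquad \Gamma = \prod_{v \in \Sigma} (1+p^2\calO_{F_v})^n, \qquad \Lambda = \ZZ_p[[\Gamma]].$$

\begin{defi}\label{defi:family}
A {\em Hida family} $(\II,\lambda,\rho)$ consists of a domain $\II \supseteq \Lambda$, finite over~$\Lambda$ and with fraction field~$Q$,
a character $\lambda = (\lambda_{v,j}): T_0 \to \II^\times$ extending the inclusion of~$\Gamma$, and a semisimple representation $\rho: G_F \to \GL_n(Q)$, subject to two conditions.
\begin{enumerate}[(a)]
\item For each $v \in \Sigma$, the group $G_{F_v}$ stabilises a full flag $\Fil_\bullet$ of~$Q^n$. Its inertia group acts on $\Fil_j/\Fil_{j-1}$ through $\eps^{1-j} \cdot (\lambda_{v,j} \circ \mathrm{Art}^{-1})$.
\item There is a Zariski dense set $\calP$ of points $x: \II \to \Qbar_p$ at which $\lambda_x$ has finite order and
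$\rho_x^{\mathrm{ss}}$ is attached to a conjugate self-dual cuspidal representation $\Pi_x$ of $\GL_n$ over~$F$ of weight zero.
The prime-to-$p$ conductors of the $\Pi_x$ are bounded, and $\bigotimes_{v \in \Sigma} \Pi_{x,v}$ contains an ordinary vector on which $T_0$ acts through~$\lambda_x$.
\end{enumerate}
The family is {\em Steinberg} at a finite place $w \nmid p$ if the image of the inertia group at~$w$ contains a regular unipotent element.
\end{defi}

The standard examples are the components, with irreducible Galois representation, of the ordinary Hecke algebras of definite unitary groups (see \cite{Ger}).
A family is Steinberg at~$w$ as soon as $\Pi_{x,w}$ is a twist of the Steinberg representation for a dense set of $x \in \calP$. Here is our main result.

\begin{thm}\label{thm:main}
Let $(\II,\lambda,\rho)$ be a Hida family that is Steinberg at some place, and let $v \in \Sigma$.
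Then for every $1 \le a \le n-1$, the representation $\Fil_{a+1}/\Fil_{a-1}$ of $G_{F_v}$ is non-split.
The Zariski closure of $\rho(G_{F_v})$ is the full Borel subgroup stabilising~$\Fil_\bullet$.
\end{thm}

The prime $p$ may be $2$ and may ramify in~$F$. The residual representation is arbitrary.
In particular, it may be induced from a character and completely split at~$v$, like the dihedral representations of~\cite{DW}.
The role of the Steinberg hypothesis is discussed in Remarks \ref{rem:necessary} and~\ref{rem:FM}.

\subsection{Application to a question of Greenberg and Coleman}

The question is whether a $p$-ordinary newform of weight $k \geq 2$ whose Galois representation splits at~$p$ must have complex multiplication (see \cite{GV}, \cite{Col}).
Ghate and Vatsal \cite{GV} proved the analogous statement for Hida families, under hypotheses on the residual representation.
They did so by passing to weight one, where Buzzard's theorem \cite{Buz} applies and Galois representations have finite image.
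Hilbert modular forms are treated in \cite{BGV} and~\cite{Zh}.
For dihedral residual representations, Castella and Wang-Erickson \cite{CWE} and Deo and Wiese \cite{DW} reach every weight when a certain part of a class group vanishes.

Beyond $\GL_2$, the closest earlier work known to us is that of Deo and Palvannan \cite{DP} on $\mathrm{GSp}_4$.
It concerns families congruent to a Yoshida lift, and assumes that certain Selmer groups are pseudo-null and cyclic.
They explain that two ingredients of \cite{GV} are missing in higher rank: a suitable modularity theorem in irregular weight, and the finiteness of the image.
For unitary groups we supply the first, and we replace the second by an $\ell$-adic argument at the Steinberg place.

\begin{cor}\label{cor:GC}
In the situation of Theorem~\ref{thm:main}, there is a non-zero $h \in \Lambda$ with the following property.
For every point $x$ with $h(x) \neq 0$ and every $v \in \Sigma$, the representation $\rho_x|_{G_{F_v}}$ has a unique composition series, and hence is indecomposable.
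Among the dominant algebraic characters of~$T_0$, ordered by their largest exponent in absolute value, the zeros of~$h$ have density zero.
\end{cor}

We do not settle the original question for an individual form, nor the case of families without a Steinberg place.

\subsection{Modularity results}\label{sec:intro-mod}

Fix $v \in \Sigma$, an embedding $\tau: F \to \Qbar \subset \Qbar_p$ inducing~$v$, and $1 \le a \le n-1$.
Call a point $x$ of~$\II$ a {\em wall point} if $\lambda_x$ is the product of $t \mapsto \tau(t_{v,1} \cdots t_{v,a})^{-1}$ and a character of finite order.
At a wall point, the eigenvalues of the Sen operator of $\rho_x$ at~$\tau$ are
\begin{equation}\label{eq:weights}
-1,\, -2,\, \dots,\, -a,\, -a,\, \dots,\, 1-n.
\end{equation}
For $n=2$, these are the points of weight one at~$\tau$.

\begin{thm}\label{thm:modularity}
Let $(\II,\lambda,\rho)$ be a Hida family such that $\rho$ has Zariski dense image in~$\GL_n$. Suppose that $\Fil_{a+1}/\Fil_{a-1}$ splits at~$v$.
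Then there are a quadratic CM extension $L/F$ and a unitary Shimura variety attached to~$L$, of signature $(a,n-a)$ at the two places above~$\tau$ and definite elsewhere,
with the following property. For a Zariski dense set of wall points~$x$, the representation $\rho_x|_{G_L}$ is attached to a non-zero classical holomorphic eigenform of weight $n-1$ on this variety.
\end{thm}

Here `attached' means that Hecke and Frobenius polynomials match at almost all places split over~$L^+$.
The canonical bundle has weight~$n$, so that weight $n-1$ lies just outside the cohomological range.

\subsection{Geometric results}

Theorem~\ref{thm:modularity} rests on a classicality theorem (Theorem~\ref{thm:classical}).
A cohomology class with values in measures on a compact set of linear forms~$s$ can be integrated against the Cauchy kernel $1/s(\bz)$, where $\bz$ is the Hodge--Tate period.
This produces a form of weight $n-1$ away from the poles of the kernel.
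We show that the cup product of the kernel with $\log \eps$ is cohomologous to an explicit cocycle that has no pole outside a set of codimension two.
Hence the form attached to a Galois invariant class extends to the whole variety.

The principle that Hodge--Tate classes of irregular weight are classical is due to Pan \cite{Pan}, for modular curves.
It was established for Siegel threefolds by Boxer, Calegari, Gee and Pilloni \cite{BCGP}; see \cite{Ji} for related work on Hilbert modular forms.
These works use the locally analytic vectors in completed cohomology, which our explicit cocycle allows us to avoid.
Integrating against a kernel on the flag variety is the method of \cite{AIS} and \cite{CHJ}. The boundedness of such maps in ordinary families goes back to Ohta~\cite{Oh}.

To deduce Theorem~\ref{thm:main}, we change the prime. A classical form can be studied $\ell$-adically, where $\ell$ is the residue characteristic of the Steinberg place.
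Theorem~\ref{thm:vanishing} shows that weight $n-1$ is too small to allow a Steinberg component.
It is an inequality of Katz--Mazur type, in the spirit of \cite{FP} and~\cite{BP}.

Apart from Scholze's results \cite{Sch13}, \cite{Sch15}, the main tools we quote are the congruence relations for partial Frobenius operators (\cite{Nek}, \cite{FN}, \cite{Lee})
and the endoscopic classification for generic parameters of unitary groups of hermitian spaces (\cite{Mok}, \cite{KMSW}).
The inputs on which the latter used to be conditional are provided by \cite{AGIKMS} and~\cite{HD}.

\subsection{Notation and conventions}

We write $\eps$ for the cyclotomic character. The map $\mathrm{Art}$ sends uniformisers to geometric Frobenius elements.
Galois representations attached to automorphic representations are normalised as in~\cite{Ger}.
A representation over~$Q$ is understood to be continuous on a finitely generated stable $\II$-lattice.
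An {\em ordinary vector} is a vector fixed by the group $N_0$ of integral upper unipotent matrices on which $U_p = \sum_{u \in N_0/\delta N_0 \delta^{-1}} u\delta$ acts by a $p$-adic unit, where $\delta = \diag(p^{n-1},\dots,p,1)$.

An assertion holds for {\em general}~$x$ if it holds outside the zero set of a non-zero element of~$\Lambda$.
Finite dimensional objects over~$Q$ have specialisations at general points, indicated by a subscript~$x$.

\begin{setup}
Throughout, we fix a prime~$p$, an embedding $\Qbar \subset \Qbar_p$ and an isomorphism $\Qbar_p \cong \CC$. The completion of $\Qbar_p$ is denoted by~$C$.
The letter $E$ stands for a finite extension of~$\QQ_p$, with residue field~$k$, which is enlarged whenever necessary.
\end{setup}

The Sen operator of a representation $H$ of $G_E$ over~$E$ is an endomorphism of $H \otimes_E C$, normalised to be $1$ for~$\eps$.
It commutes with equivariant $C$-linear maps, and its kernel is spanned by $(H \otimes_E C)^{G_E}$ (see \cite{Sen}).

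\section{$p$-adic geometry}\label{sec:geom}

This section collects two general tools.

\subsection{Hodge--Tate maps}

Let $Y$ be a smooth rigid space over~$E$ of pure dimension~$d$. For a vector bundle $\calL$ on~$Y$, write $\Lhat = \calL \otimes \Ohat$ for the associated sheaf on the pro-\'etale site.

\begin{prop}\label{prop:HT}
Let $\calL$ be a line bundle and put $\calM = \calL \otimes \Omega^d_Y$.
\begin{enumerate}[(a)]
\item There are natural maps
$$ \HT: H^d(Y,\Lhat(d)) \xrightarrow{\sim} H^0(Y,\calM), \qquad \HT': H^{d+1}(Y,\Lhat(d)) \to H^0(Y,\calM)$$
such that $\HT'(c \cup \log\eps) = \HT(c)$. There is also a compatible map $\HT: H^d(Y_C,\Lhat(d)) \to H^0(Y_C,\calM)$.
All of them commute with \'etale pull-back and with traces along finite \'etale maps.
\item Suppose that $Y$ is quasi-compact and that $\calL^+ \subset \Lhat$ is an invertible $\Ohat^+$-lattice. Then the image of $H^d(Y_C,\calL^+(d))$ under $\HT$ is bounded.
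\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $\nu$ be the projection to the \'etale site. By \cite[Proposition~6.16 and Remark~6.20]{Sch13}, the sheaf $R^i\nu_*\Ohat(d)$ equals $\Omega^d_Y$ for $i=d$,
equals $\Omega^d_Y \cdot \log\eps$ for $i=d+1$, and vanishes otherwise. Over~$C$, one again has $R^d\nu_*\Ohat(d) = \Omega^d$.
The maps are the edge maps of the Leray spectral sequences.

(b) The assertion is local. So we may assume that $\calL^+ = \Ohat^+$ and that $Y_C$ is an affinoid with ring~$R$ and a toric chart.
Let $R_\infty$ be the associated perfectoid $\ZZ_p^d$-cover.
Then $H^d(Y_C,\Ohat^+)$ is almost isomorphic to $H^d(\ZZ_p^d,R_\infty^+)$, which is a quotient of~$R_\infty^+$ (see \cite[\S\S4--5]{Sch13}).
The map $\HT$ is induced by the normalised trace $R_\infty \to R$, which is continuous.
\end{proof}

\subsection{An extension lemma}

Let $\fX$ be a flat projective $\calO_E$-scheme whose generic fibre $X^*$ is normal of pure dimension~$d$.
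Let $j: X \hookrightarrow X^*$ be a smooth open subscheme whose complement has codimension at least~$2$, and let $\calM$ be a line bundle on~$X$.
For an open subset $\fU \subseteq \fX_k$, let $X(\fU)$ be the open subspace of the adic space of~$X$ consisting of the points that specialise into~$\fU$.
We need the following form of Hartogs' theorem.

\begin{lem}\label{lem:hartogs}
\begin{enumerate}[(a)]
\item If $\fU' \subseteq \fU$ is open and dense, then $H^0(X(\fU),\calM) \to H^0(X(\fU'),\calM)$ is injective.
\item If the complement of $\fU$ has dimension at most $d-2$, then every section of $\calM$ on $X(\fU)$ extends to an algebraic section on~$X$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may assume that $\fU$ is affine. Its tube in $X^*$ is then a normal affinoid. Let $Y$ be a connected component of this tube.
The image of $Y$ in~$\fU$ is closed of dimension~$d$, so it meets~$\fU'$. As $Y$ is normal, $Y \cap X$ is connected, and the identity theorem applies.

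(b) Choose a finite morphism $g: \fX \to \PP^d_{\calO_E}$. Let $\fV \subseteq \PP^d_k$ be obtained by removing the images of $\fX_k \setminus \fU$ and of the closure of $X^* \setminus X$.
The complement of $\fV$ has codimension at least~$2$.
By the algebraic Hartogs theorem modulo each power of~$p$, every section of $\calO(i)$ on the tube of~$\fV$ is algebraic.
The sheaf $g_*j_*\calM$ on $\PP^d_E$ is coherent and reflexive, hence it is the kernel of a map between finite sums of sheaves~$\calO(i)$. So it has the same property.
Thus a section on $X(\fU)$ agrees with an algebraic section on $X(g^{-1}\fV)$, and we conclude by~(a).
\end{proof}

\section{Forms of weight $n-1$}\label{sec:forms}

\subsection{The Shimura varieties and their period maps}

\begin{setup}\label{setup:sh}
Let $L$ be an imaginary CM field in which the places of $L^+$ above~$p$ split, and let $\Sigma_L$ consist of one place above each of them.
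Let $\sigma_1,\sigma_2: L \to \Qbar$ be embeddings inducing distinct places $v_1,v_2 \in \Sigma_L$.
Let $V$ be a hermitian space of dimension~$n$ over~$L$, let $G$ be its group of similitudes with rational multiplier,
and let $X$ be the associated Shimura variety, with universal abelian scheme~$A$.
We assume that $\sigma_1$ and $\sigma_2$ occur in $\Lie A$ with multiplicity~$a$, where $1 \le a \le n-1$, and that no other embedding inducing a place of~$\Sigma_L$ occurs.
\end{setup}

We fix a sufficiently small tame level~$K^p$ and indicate the level~$K_p$ at~$p$ by a subscript when needed.
The dimension of~$X$ is $d = 2a(n-a)$. The boundary of the minimal compactification $X^*$ is empty or has codimension $2(n-1) \geq 2$.

Choose bases $e_1,\dots,e_n$ of the spaces $V \otimes_L L_v$, so that $G(\QQ_p) = \QQ_p^\times \times \prod_{v \in \Sigma_L} \GL_n(L_v)$.
Let $I$ be the product of $\ZZ_p^\times$ and the groups of invertible integral matrices that are upper triangular modulo~$p$.
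Then $I = N_0 T_L \overline{N}$. Here $N_0$ is upper unipotent, $T_L = \prod_v (\calO_{L_v}^\times)^n$, and $\overline{N}$ is the product of $\ZZ_p^\times$ and the lower unipotent part.

Let $\calX$ be the perfectoid Shimura variety over~$C$ of infinite level at~$p$. It is a pro-\'etale $K_p \times G_E$-torsor over~$X_{K_p,E}$.
We use the same letter for a representation of~$K_p$ and for the associated sheaf.
Put $V_i = V \otimes_{L,\sigma_i} E$. The $\sigma_i$-part of the Hodge--Tate sequence of~$A$ (see \cite[\S2.2]{CS}) is an exact sequence
$$ 0 \to \widehat{\calA}_i(1) \to V_i \otimes_E \Ohat \to \widehat{\calB}_i \to 0$$
on~$X_E$. Here $\calA_i = (\Lie A)_{\sigma_i}$ and $\calB_i$ are algebraic vector bundles of ranks $a$ and $n-a$. Put
$$ \calL = \det\calA_1 \otimes \det\calA_2, \qquad \calM = \calL \otimes \Omega^d_X, \qquad W = \textstyle\bigwedge^a V_1 \otimes \bigwedge^a V_2, \qquad m = 2a.$$
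By the Kodaira--Spencer isomorphism, $\Omega^d_X$ is $\calL^{-n}$ up to a flat line bundle. We call the algebraic sections of $\calM$ {\em classical forms of weight $n-1$}.

The two subbundles define the period map $\pi: \calX \to \Fl$, where $\Fl \subset \PP(W)$ is the product of the Grassmannians of $a$-planes in $V_1$ and~$V_2$.
It satisfies $\pi(yg) = g^{-1}\pi(y)$ for $g \in G(\QQ_p)$.
Let $\calF_0 \subset \calF_1 \subset W \otimes_E \Ohat$ be the first two steps of the filtration induced on~$W$.
On~$\calX$, they are the pull-backs of the tautological line and of the tangent space of the affine cone over~$\Fl$. We have
\begin{equation}\label{eq:graded}
\calF_0 = \Lhat(m), \qquad \calF_1/\calF_0 = \widehat{\calE}(m-1), \qquad \textnormal{where } \calE = \calL \otimes \textstyle\bigoplus_i \calA_i^\vee \otimes \calB_i.
\end{equation}
The difference between these two Tate twists is what makes the proof of classicality work.

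Let $\bz_0 \in W$ be the tensor product of the two vectors $e_1 \wedge \dots \wedge e_a$. Let $z_0 \in \Fl$ be the corresponding point and $s_0 \in W^\vee$ the corresponding coordinate. Put $S = Is_0$.
For $s \in S$, the hyperplane section $B_s = \{s=0\}$ of $\Fl$ is a reduced union of two Schubert divisors. Hence its singular locus $Z_s$ has dimension at most $d-2$.

The chosen bases and their duals span a self-dual $\ZZ_p$-lattice in the symplectic space $V \otimes \QQ_p$.
Through the Pl\"ucker embedding of its Lagrangian Grassmannian, we view $\Fl$ inside a projective space $\PP$ over~$\ZZ_p$ on which $I$ acts.
A bar denotes reduction to~$\PP_k$, and $\spe$ denotes specialisation.

\begin{lem}\label{lem:disjoint}
If $z \in Iz_0$ and $s \in S$, then $\overline{z} \notin \overline{B}_s$.
\end{lem}

\begin{proof}
Translating by~$I$ and then by~$N_0$, we may assume that $z=z_0$ and $s=s_0$.
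Consider the cocharacter $u \mapsto \diag(u,\dots,u,1,\dots,1)$, with $a$ entries~$u$, at $v_1$ and~$v_2$.
As $u \to \infty$, it contracts exactly the points of the dense open set $\Fl \setminus B_{s_0}$ to~$z_0$.
So $z_0$ has the largest weight occurring on the linear span of~$\Fl$, and $B_{s_0}$ lies in the sum of the spaces of smaller weight.
The weight decomposition is defined over~$\ZZ_p$, whence the claim.
\end{proof}

\begin{prop}\label{prop:model}
For $K_p$ small and $E$ large, there are a flat projective model $\fX$ of~$X^*$ and a map $\overline{\pi}: |\fX_k| \to |\PP_k|$ with the following properties.
\begin{enumerate}[(a)]
\item We have $\overline{\pi} \circ \spe = \spe \circ \pi$. The preimage under $\overline{\pi}$ of a closed set of dimension~$r$ is closed of dimension at most~$r$.
\item Away from the closure of the boundary, $\fX_k$ has a basis of affine open sets~$\fU$ such that $Y = X(\fU)$ is affinoid,
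its preimage $\widetilde{Y} \subset \calX$ is affinoid perfectoid, and the functions defined at finite level over finite extensions of~$E$ are dense in~$\calO(\widetilde{Y})$.
\end{enumerate}
These properties persist when $K_p$ is shrunk, $E$ is enlarged and $\fX$ is replaced by its normalisation in the new variety.
\end{prop}

\begin{proof}
By \cite[Theorem~IV.1.1]{Sch15}, the preimages of the standard affinoids of the Lagrangian Grassmannian in the compactified tower are affinoid perfectoid.
They come from affinoids at finite level, and the functions of finite level are dense.
Applying \cite[Lemma~II.1.1]{Sch15} as in the proof of \cite[Theorem~IV.3.1]{Sch15}, one obtains a formal model at finite level,
with an ample model of the Hodge line bundle of which the Pl\"ucker coordinates of~$\pi$ are sections modulo~$p$.

By ampleness, the $p^r$-th powers of these sections lift to characteristic zero for large~$r$. After a small perturbation, the lifts are defined over~$E$.
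They have no common zero, so they define a finite morphism $X^* \to \PP_E$. Let $\fX$ be the normalisation of $\PP_{\calO_E}$ in~$X^*$.
Let $\overline{\pi}$ be the finite map $\fX_k \to \PP_k$, followed by the inverse of the homeomorphism that raises coordinates to the $p^r$-th power.
This gives~(a). For~(b), take principal open subsets of the standard charts; their tubes are rational subsets of the affinoids above.
\end{proof}

\subsection{Cohomology with values in measures}

Let $R$ be $\calO_E$ or~$\II$, and let $\lambda: T_L \to R^\times$ be a character.
Let $\calC_\lambda$ be the module of continuous functions $\phi: I \to R$ such that $\phi(g\overline{n}t) = \lambda(t)^{-1}\phi(g)$ for $\overline{n} \in \overline{N}$ and $t \in T_L$.
The group $I$ acts by left translation. Let $\calD_\lambda \cong R[[N_0]]$ be the dual module, on which $\delta$ acts by conjugation on~$N_0$.
The function $\phi_\lambda \in \calC_\lambda$ that equals $1$ on~$N_0$ is fixed by~$N_0$, and $T_L$ acts on it through~$\lambda$. Put
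$$ H^i(\lambda) = H^i(X_{I,\Qbar},\calD_\lambda)^{\ord} \otimes_R \mathrm{Frac}(R),$$
where $\ord$ denotes the ordinary part for~$U_p$. We use two standard facts of Hida theory (see \cite{Hid} and \cite[\S6]{KT}).

\begin{enumerate}[(1)]
\item The ordinary part is computed by a perfect complex of $R$-modules whose formation commutes with base change. So for $R = \II$ and general~$x$, we have $H^i(\lambda)_x = H^i(\lambda_x)$.
\item Let $I_r \subset I$ be the subgroup whose matrices are upper unipotent modulo~$p^r$.
If $\lambda$ has finite order and $r$ is large, then evaluation at $\phi_\lambda$ identifies $H^i(\lambda)$ with the ordinary part of the $\lambda$-eigenspace of~$T_L$ in $H^i(X_{I_r,\Qbar},E)$.
\end{enumerate}

Both come from the fact that $\delta$ acts topologically nilpotently on the kernel of evaluation at~$\phi_\lambda$.

Let $X^{\ord}$ be the interior of the image of $\pi^{-1}(Iz_0)$ in~$X$. It is stable under the prime-to-$p$ Hecke correspondences.
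The next lemma shows that it meets every geometric component, at every level $K_p \subseteq I$.

\begin{lem}\label{lem:disc}
Every geometric component of $X_I$ contains an open subspace $D$, isomorphic to a closed polydisc,
such that the $I$-torsor $\calX|_{D_C}$ has an $N_0$-subtorsor on which $\pi$ is constant with value~$z_0$.
\end{lem}

\begin{proof}
Choose an orthogonal basis of~$V$ that is adapted to the signature at both $\sigma_1$ and~$\sigma_2$. It gives a CM point whose abelian variety is isogenous to $A_1 \times \dots \times A_n$.
Here $A_j[v^\infty]$ is a Lubin--Tate group if $j \le a$ and $v \in \{v_1,v_2\}$, and is \'etale for all other $j$ and $v \in \Sigma_L$.
Choose the level structure so that $\langle e_1,\dots,e_a\rangle$ corresponds to the connected part at $v_1$ and~$v_2$.
Translation by $G(\Af^p)$ and by the diagonal torus of $G(\QQ_p)$ preserves this property and reaches every component.

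On a small enough polydisc $D$ around such a point, $A$ extends to the formal polydisc and is constant modulo~$p^2$. So the \'etale parts of the groups $A[v^\infty]$ are constant.
The connected part at~$v_i$ is constant too, by Grothendieck--Messing theory.
Indeed, its Hodge filtration is a direct summand which, after inverting~$p$, has to be the sum of the eigenspaces for the embeddings other than~$\sigma_i$.
Hence the geometric monodromy lies in~$N_0$. The Hodge--Tate subspace of $V_i$ is the one given by the connected part, that is, $\pi = z_0$.
\end{proof}

We fix one such disc, with its subtorsor, in each component. Then $\phi_\lambda$ defines a map of sheaves $\calD_\lambda \to R$ on~$D_C$.
For $R = \calO_E$, composing with $\HT$ and ignoring Tate twists gives
$$ \ev_D: H^d(\lambda) \to H^0(D_C,\Omega^d).$$

\subsection{Classicality}

Let $\omega$ be the character through which $T_L$ acts on~$\bz_0$. In this subsection, $\lambda = \omega^{-1}\psi$ with $\psi$ of finite order, and $K_p \subseteq I$ fixes~$\phi_\psi$.
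If $\phi$ is a function on~$S$ that is homogeneous of degree~$-1$, then $g \mapsto \phi_\psi(g)\phi(gs_0)$ transforms like an element of~$\calC_\lambda$. So $\phi$ can be integrated against~$\calD_\lambda$.

Let $\calK$ be the pro-\'etale sheaf of continuous maps $S \to \calF_0$ that are homogeneous of degree~$-1$. Integration is a pairing $\calD_\lambda \times \calK \to \calF_0$, which we denote by angle brackets.
For a local generator $\bz$ of~$\calF_0$, the {\em Cauchy kernel}
$$ \kappa(s) = \bz/s(\bz)$$
is independent of~$\bz$. By Lemma~\ref{lem:disjoint}, it is a section of $\calK$ over~$X^{\ord}$. We obtain a map
$$ \ES: H^d(\lambda) \otimes_E C(d-m) \to H^0(X^{\ord}_C,\calM), \qquad c \mapsto \HT\langle c,\kappa\rangle,$$
which commutes with $G_E$ and with the prime-to-$p$ Hecke operators.
On the subtorsor of Lemma~\ref{lem:disc}, the kernel corresponds to $\phi_\lambda \cdot \bz_0$. Hence, at level~$I_r$,
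\begin{equation}\label{eq:ES-ev}
\ES(c)|_{D_C} = \bz_0 \otimes \ev_D(c).
\end{equation}

\begin{thm}\label{thm:classical}
Let $H \subseteq H^d(\lambda)$ be a $G_E$-stable subspace whose Sen operator is semisimple.
Assume that some prime-to-$p$ Hecke operator restricts to an automorphism of~$H$ and annihilates $H^i(\lambda)$ for all $i<d$.
Then for every $c \in H \otimes_E C(d-m)$, the section $\ES(c)$ is the restriction of a classical form of weight $n-1$.
\end{thm}

\begin{proof}
Classical forms are determined by their restriction to~$X^{\ord}$. So we are free to shrink $K_p$ and to enlarge~$E$.

\smallskip\noindent
\textbf{Step 1: passing to a class over~$E$.}
For an affinoid~$Y$, we have $H^0(Y_C,\calM) = H^0(Y,\calM) \mathbin{\widehat{\otimes}}_E C$.
So the target of $\ES$ embeds equivariantly into a product of copies of~$C$, and $\ES$ kills the image of the Sen operator.
That operator is semisimple, so we may assume that $c$ is fixed by~$G_E$.

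Then $c$ is the image of the identity in $H \otimes H^\vee$ under an equivariant map $H^\vee \to C(d-m)$.
Consider the ordinary part of the Hochschild--Serre spectral sequence for $\calD_\lambda \otimes H^\vee$. It is obtained from an inverse limit of spectral sequences of finite groups by inverting~$p$.
The Hecke operator in the statement kills the targets of all differentials leaving $H^0(G_E,H^d(\lambda) \otimes H^\vee)$.
So the identity lifts to $H^d(X_E,\calD_\lambda \otimes H^\vee)$. Pushing forward, we get a class
$$ \tilde{c} \in H^d(X_E,\calD_\lambda \otimes \Ohat(d-m)) \quad \textnormal{with} \quad \ES(c) = \HT\langle \tilde{c},\kappa\rangle.$$

\smallskip\noindent
\textbf{Step 2: localising on~$S$.}
Fix $s_1 \in S$. We shall prove that $\HT\langle \tilde{c},1_{S'}\kappa\rangle$ is classical for every open and closed subset $S'$ of a small enough neighbourhood of $s_1$ in the projectivisation of~$S$.
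Here $K_p$ is shrunk so as to stabilise~$S'$. The theorem then follows by compactness.
From now on, we write $\kappa$ for $1_{S'}\kappa$. The letter $s$ denotes a representative, close to~$s_1$, of a point of~$S'$.

Take $\fX$ as in Proposition~\ref{prop:model}. Let $\fU^0$ be the complement of $\overline{\pi}^{-1}(\overline{B}_{s_1})$.
It is dense in~$\fX_k$, and $X(\fU^0)$ contains $X^{\ord}$ by Lemma~\ref{lem:disjoint}.
The form $s_1$ has no zero on the quasi-compact space $\Fl \setminus \spe^{-1}(\overline{B}_{s_1})$. So we may assume that
\begin{equation}\label{eq:close-z}
s(\bz)/s_1(\bz) \in 1 + p^2\Ohat^+ \quad \textnormal{over } X(\fU^0).
\end{equation}
Then $\kappa$, and with it $f^0 := \HT\langle \tilde{c},\kappa\rangle$, is defined on all of~$X(\fU^0)$.

Let $\fU$ be obtained from $\fX_k$ by removing $\overline{\pi}^{-1}(\overline{Z}_{s_1})$ and the closure of the boundary. Its complement has dimension at most $d-2$.
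Cover $\fU$ by finitely many affine open sets $\fU_i$ as in Proposition~\ref{prop:model}~(b).

\smallskip\noindent
\textbf{Step 3: a cocycle without poles.}
Let $Y = X(\fU_i)$. The form $s_1$ vanishes on the tangent space of the cone only at the points of~$Z_{s_1}$.
So $s_1: \calF_1(\widetilde{Y}) \to \calO(\widetilde{Y})$ is surjective, and there is $y_0$ with $s_1(y_0) = 1$.
The surjection $\calF_1(\widetilde{Y}) \to \widehat{\calE}(m-1)(\widetilde{Y})$ of finite projective modules is open, and the sections of finite level are dense in its target.
After shrinking $K_p$ and enlarging~$E$, we thus find $y \in \calF_1(\widetilde{Y})$, as close to $y_0$ as we like,
whose image is the product of an element of $\calE(Y)$ and a generator of $\ZZ_p(m-1)$.

For $\gamma \in K_p \times G_E$, put $\gamma * y = \eps(\gamma)^{1-m}\gamma y$. By \eqref{eq:graded}, the difference $\gamma * y - y$ lies in~$\calF_0$.
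We shrink the group and the neighbourhood of~$s_1$ once more. By continuity, we can arrange that
\begin{equation}\label{eq:close-y}
\eps(\gamma) \in 1 + p^2\ZZ_p \quad \textnormal{and} \quad s(\gamma * y) \in 1 + p^2\calO^+(\widetilde{Y}) \quad \textnormal{for all } \gamma \textnormal{ and } s.
\end{equation}
For two elements $y',y''$ of the $*$-orbit of~$y$, define a section of $\calK$ over~$\widetilde{Y}$, supported on~$S'$, by
$$ \xi(y',y'')(s) = \frac{y''-y'}{s(y')} \sum_{j \geq 1} \frac{1}{j}\left(-\frac{s(y''-y')}{s(y')}\right)^{j-1}.$$
This is the power series expansion of $\kappa(s)\log\big(s(y'')/s(y')\big)$, but it involves no division by~$s(\bz)$.
The functional equation of the logarithm gives the identity of power series
$$\xi(y',y'') + \xi(y'',y''') = \xi(y',y''').$$
Moreover, $\xi$ does not change when both arguments are multiplied by the same scalar. So $\gamma\,\xi(y',y'') = \xi(\gamma * y',\gamma * y'')$.
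Consequently, $\xi_\gamma := \xi(y,\gamma * y)$ is a continuous cocycle. It defines a class $\xi \in H^1(Y,\calK)$, and we put
$$ f_i = \HT'\langle \tilde{c},\xi\rangle \in H^0(Y,\calM).$$

\smallskip\noindent
\textbf{Step 4: $f_i$ extends~$f^0$.}
We check that $f_i = f^0$ on $Y \cap X(\fU^0)$. This can be done \'etale locally.
So we may assume that $\calL$ is trivial, which gives a generator $\bz$ of~$\calF_0$ with $\gamma\bz = \eps(\gamma)^m\bz$.
We may also assume that there is a unit $u$ of finite level, fixed by all~$\gamma$, with $u/s_1(\bz) \in 1+p^2\Ohat^+$.
By \eqref{eq:close-z} and \eqref{eq:close-y}, the function $b(s) = u\,s(y)/s(\bz)$ takes values in $1+p^2\Ohat^+$. It is homogeneous of degree~$0$ and satisfies
$$ \frac{(\gamma b)(s)}{b(s)} = \eps(\gamma)^{-1}\,\frac{s(\gamma * y)}{s(y)}.$$
Therefore, $\eta = \kappa \log b$ is a section of~$\calK$ with
$$ \gamma\eta - \eta = \xi_\gamma - \kappa\log\eps(\gamma).$$
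So $\xi = \kappa \cup \log\eps$ in cohomology. By Proposition~\ref{prop:HT}~(a),
$$f_i = \HT'\big(\langle \tilde{c},\kappa\rangle \cup \log\eps\big) = \HT\langle \tilde{c},\kappa\rangle = f^0.$$

\smallskip\noindent
\textbf{Step 5: gluing.}
By Step~4 and Lemma~\ref{lem:hartogs}~(a), the sections $f^0$ and $f_i$ agree on all overlaps. They glue to a section on $X(\fU^0 \cup \fU)$, which is classical by Lemma~\ref{lem:hartogs}~(b).
\end{proof}

\subsection{Vanishing}

\begin{setup}\label{setup:ell}
In addition to Set-up~\ref{setup:sh}, let $\ell \neq p$ be a prime such that the places of $L^+$ above~$\ell$ split in~$L$. Let $w \mid \ell$ be a place of~$L$, with uniformiser~$\varpi$.
Assume that the level has a direct factor $K_w \subset \GL_n(L_w)$ which lies in the upper triangular Iwahori subgroup and contains all its elements of determinant~$1$.
Fix $t = \diag(\varpi^{c_1},\dots,\varpi^{c_n})$ with $c_1 > \dots > c_n$ and $\sum c_j = 0$, and put $U_w = [K_w t K_w]$.
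\end{setup}

The Iwahori--Hecke algebra of $\SL_n$ acts on the Steinberg representation through the sign character, and $t$ has even length.
So $U_w$ acts by~$1$ on the $K_w$-invariants of any twist of the Steinberg representation.

\begin{thm}\label{thm:vanishing}
A classical form of weight $n-1$ that is fixed by $U_w$ is zero.
\end{thm}

\begin{proof}
The space of classical forms and the operator $U_w$ are defined over~$\Qbar$. So we may assume that the form~$f$ is defined over a number field.
Choose an embedding $\Qbar \to \Qbar_\ell$ for which $\sigma_1$ induces~$w$.
In this proof, we work over a large finite extension of~$\QQ_\ell$. The objects $V_i$, $W$, $\calF_0$ and $\pi$ are replaced by their $\ell$-adic versions, and Proposition~\ref{prop:HT} is used for the prime~$\ell$.

The group $\SL_n(L_w)$ acts on $V_i$ through the standard representation, through its dual, or trivially. Call $i$ {\em active} in the first two cases; thus $1$ is active.
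For active~$i$, use the standard basis of~$V_i$ or the reversed dual basis.
Then the level group $K_\ell$ acts by integral matrices that are upper triangular modulo~$\varpi$.
The element $t$ acts as $\diag(t_{i,1},\dots,t_{i,n})$, with entries of strictly decreasing valuation and of product~$1$.
For inactive~$i$, choose any $K_\ell$-stable lattice.
These lattices induce a lattice in~$W$. Intersecting with $\calF_0$ and untwisting gives an $\Ohat^+$-lattice $\calL^+ \subset \Lhat$. Put
$$ \beta = \prod_{i \textnormal{ active}} t_{i,1} \cdots t_{i,a}, \quad \textnormal{so that } |\beta|_\ell < 1.$$

Let $\Fl^\circ \subset \Fl$ be the locus where, for each active~$i$, the $a$-plane in $V_i$ is congruent modulo~$\varpi$ to the span of the first $a$ basis vectors.
It is a quasi-compact open set, stable under $K_\ell$ and under~$t^{-1}$.
Over~$\Fl^\circ$, the norm of a vector on the tautological line is the absolute value of its leading Pl\"ucker coordinate in the active factors, times the norm in the inactive one.
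Hence, for $z \in \Fl^\circ$, the element $t$ maps the lattice in the line $t^{-1}z$ onto $\beta$ times the lattice in the line~$z$.

Let $Y \subset X$ be the locus where $A$ has potentially good reduction and the period lies in~$\Fl^\circ$. It is open and quasi-compact.
By the preceding paragraph, $\beta^{-1}U_w$ defines an endomorphism of $H^d(Y,\calL^+(d))$.
By Proposition~\ref{prop:HT}, the image of this group in $H^0(Y,\calM)$ is bounded and contains a non-zero multiple of~$f|_Y$.
So the sections $\beta^{-r}U_w^r f|_Y = \beta^{-r}f|_Y$ remain bounded as $r \to \infty$. This forces $f|_Y = 0$.

Finally, every geometric component of~$X$ contains a CM point.
An element of $\SL_n(L_w)$ moves the active components of its period into the big cells, and a power of~$t$ then moves the period into~$\Fl^\circ$.
As $\SL_n(L_w)$ preserves components, $Y$ meets each of them. Thus $f=0$.
\end{proof}

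\section{Local monodromy of Hida families}\label{sec:nt}

We now prove the results stated in the introduction. Let $(\II,\lambda,\rho)$ be a Hida family.

\subsection{Monodromy groups}

\begin{lem}\label{lem:groups}
\begin{enumerate}[(a)]
\item For $v \in \Sigma$, the Zariski closure of $\rho(G_{F_v})$ is the Borel subgroup stabilising $\Fil_\bullet$ if and only if none of the representations $\Fil_{a+1}/\Fil_{a-1}$ splits.
\item If the family is Steinberg at some place, then $\rho$ has Zariski dense image in~$\GL_n$.
\end{enumerate}
\end{lem}

\begin{proof}
The characters on the graded pieces of $\Fil_\bullet$ are multiplicatively independent, already on inertia.
So the Zariski closure of $\rho(G_{F_v})$ contains a maximal torus of~$\GL_n$, and it is generated by this torus and some root groups.
It contains the $a$-th simple root group exactly when $\Fil_{a+1}/\Fil_{a-1}$ is non-split. This proves~(a).

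The identity component of the Zariski closure of $\rho(G_F)$ is reductive and has maximal rank. Hence it is a block diagonal subgroup.
If it contains a regular unipotent element, there is only one block.
\end{proof}

\subsection{Realising the family in cohomology}

\begin{setup}\label{setup:nt}
Assume that $\rho$ has Zariski dense image. Fix $v$, $\tau$ and $a$ as in section~\ref{sec:intro-mod}, and view $F$ inside $\Qbar$ through~$\tau$.
If the family is Steinberg at some place, fix such a place and let $\ell$ be its residue characteristic.
\end{setup}

Call a finite place of $F^+$ {\em bad} if it ramifies in~$F$, divides~$\ell$, or lies below a place where some $\Pi_x$ ramifies.
By weak approximation, there is a totally real quadratic extension $L^+/F^+$ in which the places above~$p$ split,
and whose completion at each bad place that is not split in~$F$ is that of~$F$.
Put $L = FL^+$. Then $L/L^+$ is unramified at all finite places and split above all bad ones.

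Let $\Sigma_L$ be the set of places above~$\Sigma$, and let $\sigma_1,\sigma_2$ be the two extensions of~$\tau$.
The signatures required in Set-up~\ref{setup:sh} come in equal pairs. So there is no parity obstruction to choosing $V$ with these signatures such that its unitary group $U$ is quasi-split at all finite places.

We view $\lambda$ as a character of $T_L$ through the norm $T_L \to T_0$. At a wall point, $\lambda_x$ then has the form $\omega^{-1}\psi$ with $\psi$ of finite order.
Let $\TT$ be the product of the spherical Hecke algebras of~$G$ at the primes, other than $p$ and~$\ell$, at which $K^p$ is hyperspecial.
We may replace $\II$ by a finite extension, since this affects neither Definition~\ref{defi:family} nor the statements to be proved.

\begin{prop}\label{prop:realise}
For suitable $K^p$ and~$\II$, there are an eigenspace $\bH \subseteq H^d(\lambda)$ of~$\TT$, one of the discs~$D$, and a Zariski dense subset $\calP' \subseteq \calP$ with the following properties.
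\begin{enumerate}[(a)]
\item For $x \in \calP'$, the space $\bH_x$ lies in cuspidal cohomology, its Hecke eigenvalues match the base change of~$\Pi_x$ to~$L$, and $\ev_D(\bH_x) \neq 0$.
\item The system of eigenvalues of $\bH$ does not occur in $H^i(\lambda)$ for $i \neq d$.
\item If the family is Steinberg, then $K^p$ is as in Set-up~\ref{setup:ell} and $U_w$ acts on $\bH$ by~$1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x \in \calP$ be general. Then $\rho_x|_{G_L}$ is irreducible, so the base change $\Pi$ of $\Pi_x$ to~$L$ is cuspidal.
In the Steinberg case, let $w$ be a place of~$L$ above the chosen place. The monodromy operator of $\rho_x$ at~$w$ has rank $n-1$.
By local-global compatibility \cite{Car}, $\Pi_w$ is then a twist of the Steinberg representation.

As $\Pi$ is cuspidal, every member of its packet on~$U$ occurs in the discrete spectrum (\cite[Theorem~1.7.1]{KMSW}).
Choose the member that is the holomorphic discrete series at the two indefinite places and is spherical, for fixed hyperspecial subgroups, at the non-split finite places.
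It is tempered at infinity, hence cuspidal.
It gives a non-zero holomorphic cuspidal $d$-form which is ordinary, on which $T_L$ acts through~$\lambda_x$, and which is fixed by $U_w$ in the Steinberg case.
Since the conductors are bounded, $K^p$ can be chosen independently of~$x$.

The locally symmetric space of~$U$ is a union of components of $X_{I_r}(\CC)$. Extend the form by zero and project it to a suitable isotypic component for~$G$.
We obtain a non-zero $\TT$-eigenform $f \in H^0(X_{I_r},\Omega^d)$ with the same properties, whose Hecke eigenvalues have base change~$\Pi$.

By Franke's theorem \cite{Fr}, the Hecke eigenvalues on the complement of cuspidal cohomology come from proper Levi subgroups.
Their base changes are proper isobaric sums, so they differ from $\Pi$ by~\cite{JS}.
Hence the generalised $\TT$-eigenspace of~$f$ in $H^*(X_{I_r,\Qbar},\Qbar_p)$ is cuspidal, and in particular it is a genuine eigenspace.
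The representations contributing to it restrict to members of the packet of~$\Pi$.
These are discrete series at infinity, so the eigenspace is concentrated in degree~$d$. In the Steinberg case, $U_w$ acts on it by~$1$.

Being square integrable, $f$ extends to a smooth compactification of~$X_{I_r}$.
By the Hodge--Tate decomposition of that compactification, $f$ lies in the image of $H^d(X_{I_r,\Qbar},E) \otimes_E C$ under~$\HT$.
The map $\HT$ commutes with all Hecke operators. So $f$ comes from the corresponding $\TT$-eigenspace in $H^d(\lambda_x) \otimes_E C$.
The group $T_L$ permutes transitively the components of $X_{I_r}$ above a given component of~$X_I$, and $f$ is an eigenvector for it.
So $f$ is non-zero on one of our discs~$D$. Thus $\ev_D$ is non-zero on this eigenspace.

Enlarge $\II$ so that it contains the eigenvalues of $\TT$ on all the spaces $H^i(\lambda)$.
For general~$x$, the eigenspaces in $H^i(\lambda_x)$ are the specialisations of those in~$H^i(\lambda)$.
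There are finitely many eigenspaces and finitely many discs. So one pair $(\bH,D)$ arises from a Zariski dense set of $x \in \calP$.
This gives~(a), and (b) and (c) follow by density.
\end{proof}

Next we relate the Galois action on $\bH$ to~$\rho$. The argument is a variant of the semisimplicity criteria of \cite{Nek} and~\cite{FN}.

\begin{prop}\label{prop:tannaka}
There are a number field $M \supseteq F$ and an algebraic representation $\mathsf{r}$ of~$\GL_n$ such that $\End(\bH) \cong \mathsf{r} \circ \rho$ as representations of~$G_M$.
\end{prop}

\begin{proof}
Let $M$ be the Galois closure of~$L$. We use the congruence relations for partial Frobenius operators (\cite[Appendix]{Nek}, \cite{FN}; see also \cite[\S2]{Lee}), in the following form.
For almost all primes $\fq$ of~$M$ of degree one, $\Frob_\fq$ acts on the intersection cohomology of~$X^*$, hence on the interior cohomology of~$X$, as a product $\varphi_0\varphi_1\varphi_2$.
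The factors commute with each other and with the Hecke operators. The factor $\varphi_0$ is a central element of~$\TT$.
For $i=1,2$, the factor $\varphi_i$ is annihilated by the Hecke polynomial of the $a$-th exterior power at the place $\sigma_i^{-1}(\fq)$.

Let $x \in \calP'$. Both embeddings $\sigma_i$ extend~$\tau$. So on~$\bH_x$, the roots of each Hecke polynomial are, up to a common factor and depending on conventions,
the eigenvalues of $\bigwedge^a \rho_x(\Frob_\fq)$ or their inverses. If these eigenvalues are distinct, then $\Frob_\fq$ acts semisimply on~$\bH_x$.

Let $\Xi$ be the set of weights of the representation $\End(\bigwedge^a)^{\otimes 2}$ of~$\GL_n$, taken without multiplicities.
For $g \in \GL_n$, put $P_g(Z) = \prod_{\chi \in \Xi} (Z - \chi(g))$, where $\chi$ is evaluated on the eigenvalues of~$g$.
Let $\Delta(g)$ be the discriminant of the characteristic polynomial of $\bigwedge^a g$. We have shown that
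\begin{equation}\label{eq:relation}
\Delta(g)\,P_g(g') = 0
\end{equation}
whenever $(g,g')$ is the image of $\Frob_\fq$ in $\GL_n \times \GL(\End \bH_x)$.
By Chebotarev's theorem and the density of~$\calP'$, relation \eqref{eq:relation} holds on the Zariski closure $\calG$ of the image of $G_M$ in $\GL_n \times \GL(\End \bH)$.
Every component of $\calG$ surjects onto~$\GL_n$, on which $\Delta$ is not identically zero. Hence $P_g(g') = 0$ on all of~$\calG$.

We have to show that the kernel $\calN$ of $\calG \to \GL_n$ is trivial. For scalar~$g$, the polynomial $P_g$ is a power of $Z-1$.
So $\calN$ is unipotent, $\calG$ has a Levi decomposition $\calN \rtimes \GL_n$, and the centre of $\GL_n$ acts trivially on $\End\bH$, hence on~$\Lie\calN$.
Every non-zero representation of $\mathrm{PGL}_n$ has the weight zero.
So if $\calN \neq 1$, some element $u \neq 1$ of~$\calN$ commutes with the diagonal torus.
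For generic $g$ in this torus, $P_g$ has simple roots, so $gu$ acts semisimply on~$\End\bH$. But its unipotent part is~$u$, a contradiction.
\end{proof}

\subsection{Proofs of the main results}

\begin{lem}\label{lem:dense}
The wall points $x$ with $\ev_D(\bH_x) \neq 0$ are Zariski dense.
\end{lem}

\begin{proof}
Suppose not. Choose a non-zero $h \in \Lambda$ such that $\ev_D(\bH_x) = 0$ at all wall points with $h(x) \neq 0$.
We may assume that $\II[1/h]$ is \'etale over $\Lambda[1/h]$ and that $\bH$ specialises well wherever $h \neq 0$.

Let $c \in H^d(X_{I,\Qbar},\calD_\lambda)^{\ord}$ be a class whose image lies in~$\bH$.
Restrict $hc$ to~$D_C$, evaluate at~$\phi_\lambda$, and apply the trace $\II \to \Lambda$. This gives a class $c' \in H^d(D_C,\Lambda)$.
A continuous function $\phi: \Gamma \to \ZZ_p$ defines a linear form on~$\Lambda$, and we put
$$ \mu(\phi) = \HT(\phi_* c') \in H^0(D_C,\Omega^d).$$
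By Proposition~\ref{prop:HT}~(b), $\mu$ is a bounded measure on~$\Gamma$. For a character $\theta$ of~$\Gamma$, we have $\mu(\theta) = 0$ if $h(\theta) = 0$. Otherwise,
$$ \mu(\theta) = h(\theta) \sum_{x \textnormal{ above } \theta} \ev_D(c_x).$$
So $\mu$ vanishes on the product of the character $t \mapsto \tau(t_{v,1} \cdots t_{v,a})^{-1}$ with any character of finite order.
These products span a dense space of functions, whence $\mu = 0$.

The same holds for every $\II$-multiple of~$c$, and $\II$ separates the points above~$\theta$. Thus $\ev_D(c_x) = 0$ at every point $x$ with $h(x) \neq 0$.
This contradicts Proposition~\ref{prop:realise}~(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modularity}.]
Let $x$ be a general wall point. By~\eqref{eq:weights}, the only repeated eigenvalue of the Sen operator of $\rho_x|_{G_E}$ is~$-a$.
Its generalised eigenspace is accounted for by the specialisation of $\Fil_{a+1}/\Fil_{a-1}$, which splits. So this Sen operator is semisimple.
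By Proposition~\ref{prop:tannaka}, the Sen operator of $\End(\bH_x)$ is semisimple too, and hence so is that of~$\bH_x$.

By Proposition~\ref{prop:realise}~(b), some element of $\TT \otimes \II$ acts on $\bH$ by a non-zero scalar and annihilates $H^i(\lambda)$ for $i<d$. This remains true at~$x$.
So Theorem~\ref{thm:classical} applies, and $\ES$ maps $\bH_x$ to classical eigenforms of weight $n-1$.
Their eigenvalues match $\rho_x|_{G_L}$, because the eigenvalues on $\bH$ match $\rho|_{G_L}$ on the dense set~$\calP'$.
By \eqref{eq:ES-ev} and Lemma~\ref{lem:dense}, the image of $\bH_x$ is non-zero for a Zariski dense set of wall points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
By Lemma~\ref{lem:groups}~(b), $\rho$ has Zariski dense image. Suppose that $\Fil_{a+1}/\Fil_{a-1}$ splits for some~$a$.
The preceding proof then produces a non-zero classical form of weight $n-1$ in the image of some~$\bH_x$.
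By Proposition~\ref{prop:realise}~(c), it is fixed by~$U_w$. This contradicts Theorem~\ref{thm:vanishing}.
The assertion on the Zariski closure follows from Lemma~\ref{lem:groups}~(a).
\end{proof}

\begin{rem}\label{rem:necessary}
Some hypothesis on the family is needed in Theorem~\ref{thm:main}, since families induced from a character are locally split.
Nor is it enough that some inertia group has infinite image.
Indeed, let $n \geq 4$ be even, and take a Steinberg family of rank $n/2$ over a quadratic CM extension of~$F$ in which the places above~$p$ split.
Its induction to~$F$ is decomposable at every place above~$p$.
\end{rem}

\begin{rem}\label{rem:FM}
Without a Steinberg place, the two conjectures studied in \cite{DW} are linked as follows.
If $\rho$ is a sum of characters at every place above~$p$, then a dense set of its specialisations is potentially unramified above~$p$.
The unramified Fontaine--Mazur conjecture predicts that these have finite image. By Jordan's theorem, $\rho$ would then be abelian on an open subgroup.
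Our proof avoids that conjecture by letting only two weights coincide, and this is also why it detects the vanishing of a single class~$c_a$.
\end{rem}

\subsection{Application to a question of Greenberg and Coleman}

\begin{proof}[Proof of Corollary~\ref{cor:GC}.]
By Theorem~\ref{thm:main}, for each $v$ and~$a$ there are two elements of $G_{F_v}$ that do not commute on $\Fil_{a+1}/\Fil_{a-1}$.
Choose $h$ such that $\rho$ and the flags specialise, and these pairs still do not commute, wherever $h(x) \neq 0$.
Then all the specialisations of $\Fil_{a+1}/\Fil_{a-1}$ are non-split.
A stable line that lies in $\Fil_{a+1}$ but not in $\Fil_a$, for some $a \geq 1$, would split one of them. So $\Fil_1$ is the only stable line.
By induction, $\Fil_\bullet$ is the only composition series.

The algebraic characters of $T_0$ are indexed by $\ZZ^N$, where $N = n[F^+:\QQ]$. The value of $h$ at them extends to a rigid analytic function on~$\ZZ_p^N$.
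This function is non-zero, because polynomial functions are dense among the continuous functions on~$\Gamma$.
Its zero set is therefore closed and of Haar measure zero. So the proportion of residue classes modulo~$p^r$ that meet it tends to zero, and it has density zero in~$\ZZ^N$.
As the dominant characters have positive density, the corollary follows.
\end{proof}

\end{document}
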